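# Non-archimedean hyperbolicity of moduli spaces of polarized varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a non-archimedean version of the Viehweg–Zuo hyperbolicity theorem, in its big Picard form. Let $U$ be the base of a family of polarized manifolds with semi-ample canonical bundle and quasi-finite moduli map. Every rigid analytic map from a punctured disc to $U$ extends across the puncture, as a map to any compactification. This holds over all discretely valued $p$-adic fields and all complete fields of residue characteristic $0$. When the period map is quasi-finite, we prove it over every complete non-archimedean field of characteristic $0$, including $\mathbb C_p$. This answers questions of Javanpeykar–Vezzani and Sun.

## 1. Introduction

Throughout, $K$ is a field of characteristic $0$, complete for a nontrivial non-archimedean absolute value. Let $\Delta=\{|z|\le 1\}$ and $\Delta^*=\Delta\setminus\{0\}$. Varieties are reduced and quasi-projective. An analytic map $\Delta^*\to U^{\rm an}$ *extends* if it extends to $\Delta\to\overline U^{\rm an}$ for every compactification $\overline U$. We call $U$ *Picard hyperbolic* if every such map, defined over any finite extension of $K$, extends.

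Over $\mathbb C$, Viehweg and Zuo [VZ] proved that moduli stacks of canonically polarized manifolds contain no entire curves. Deng [De1] extended this to semi-ample canonical bundles, and Deng–Lu–Sun–Zuo [DLSZ] proved the big Picard theorem. These results need no Torelli theorem. Sun [Sun, §5] raised the non-archimedean problem.

### Previous results

- Cherry–Ru [CR] proved extension for maps along which some logarithmic symmetric differential, vanishing on an ample divisor, is nonzero.
- Using this, Sun [Sun] treated families of Griffiths–Yukawa length one, in particular $\mathcal M_g$ with level structure. He asked whether analytic maps from varieties to $\mathcal A_g^{[N]}$, $N\ge3$, are algebraic over every algebraically closed $K$ [Sun, Question 1.2].
- Javanpeykar–Vezzani [JV, Theorem 1.8] proved that analytic maps from connected algebraic groups to $\mathcal A_g^{[N]}$ are constant in residue characteristic $0$. They left residue characteristic $p$ open.
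- Oswal–Shankar–Zhu [OSZ] proved extension for Shimura varieties of abelian type over discretely valued $p$-adic fields. Oswal–Pappas [OP] treated local Shimura varieties.
- Bakker–Oswal–Shankar–Yao [BOSY] treated all Shimura varieties for large $p$. They also treated geometric period images for large $p$, under a good reduction hypothesis. Their fields are discretely valued.

### New results

**Theorem A.** *Assume that $K$ is discretely valued or has residue characteristic $0$. Let $\mathcal X\to U$ be a smooth projective family of polarized, geometrically connected varieties with semi-ample canonical bundle. Let $\mu$ be the map from $U$ to the coarse moduli space.*

1. *If $U$ is geometrically integral and $\mu$ is generically finite onto its image, there is a closed $\Sigma\subsetneq U$ such that every $f:\Delta^*\to U^{\rm an}$ with image not contained in $\Sigma$ extends.*
2. *If $\mu$ is quasi-finite, then $U$ is Picard hyperbolic.*

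There is no condition on $p$ or on the reduction, and the period map of $\mathcal X$ may be constant.

We call the period map of a filtered connection $V$ on $U$ *quasi-finite* if the Kodaira–Spencer map $T\to\operatorname{End}(\operatorname{gr}V)$ is generically injective on every irreducible subvariety of $U_{\overline K}$.

**Theorem B.** *Let $K$ be arbitrary. Then $U$ is Picard hyperbolic in each of the following cases:*

1. *$U$ carries a smooth projective family whose cohomology in some degree has quasi-finite period map;*
2. *$U$ is any Shimura variety of neat level, and $K$ contains its reflex field.*

By local Torelli, Theorem A(2) therefore holds over every $K$ when the fibres have trivial canonical bundle.

**Corollary C.** *Let $K$ and $U$ be as in Theorem A(2) or Theorem B. Every analytic map from a $K$-variety to $U$ is algebraic. Every analytic map from a connected algebraic group to $U$ is constant.*

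For $U=\mathcal A_g^{[N]}$, this settles Sun's Question 1.2 and the question of Javanpeykar–Vezzani completely. We do not prove Theorem A over $\mathbb C_p$ without a hypothesis on the period map. We also do not address the several-variable extension statements of [OSZ, BOSY].

### Method

The idea we take from [OSZ, §5] is that a $\mathbb Z_p$-local system on $\Delta^*$ has no essential singularity, and that the $p$-adic Riemann–Hilbert correspondence passes this property to the Hodge filtration. There it is applied after lifting to a Rapoport–Zink space.

In Theorem A there is no such space. Moreover, the local system we use is auxiliary, and its singular points in $\Delta^*$ may accumulate at $0$. We therefore turn the idea into a growth estimate, Theorem 3.1, in which the $\mathbb Z_p$-lattice plays the role of the Hodge metric. Lattices are used similarly to prove semistability on proper spaces in [Wü].

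Section 2 states the results we quote. Section 3 deduces everything from the estimate, which is proved in Sections 4–6.

## 2. Hodge-theoretic input

### 2.1. Variations

Let $F\subset\mathbb C$ be a number field. A *variation* on a smooth $F$-variety is a vector bundle $V$ with a regular integrable connection and a filtration, satisfying two conditions.

- **(H)** Over $\mathbb C$, it underlies a polarizable integral variation of Hodge structure (VHS).
- **(P)** For each finite place $v$, there are a finite extension $k/F_v$ and a de Rham $\mathbb Z_p$-local system $\mathbb L$ over $k$ with $D_{\rm dR}(\mathbb L)\cong V_k^{\rm an}$ as filtered connections.

Variations are stable under pullback, tensor and exterior products, and Tate twists [LZ, Theorem 3.9]. The cohomology of a smooth projective family is a variation [Sch, Theorem 8.8]. So is the adjoint VHS on a neat Shimura variety [DLLZ, Theorem 1.5 and §5], whose period map is immersive.

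A variation on a $K$-variety is the pullback of a variation over some $F$ embedded in $K$. By spreading out, this includes the cohomology of any smooth projective family over $K$.

A *log pair* $(Y,B)$ is a smooth projective variety with a simple normal crossing divisor. A variation on $Y\setminus B$ has a canonical extension to $Y$, again denoted $V$. This is the logarithmic extension with residue eigenvalues in $\mathbb Q\cap[0,1)$, and it is filtered by subbundles (Deligne, Schmid). Its Higgs bundle is
$$E=\bigoplus E^q=\operatorname{gr}V,\qquad \theta:E^q\to E^{q-1}\otimes\Omega^1_Y(\log B).$$

**Remark 2.1.** Such data over $K$ are pulled back from data $(Y_1,B_1,V_1)$ over $F$, along a map $Y\to Y_{1,K}$ under which $B$ is the preimage of $B_1$. To see this, spread out $(Y,B,V)$ over a smooth finitely generated $F$-subalgebra of $K$, so that $B$ has relative normal crossings. Then compactify the total space. Restriction to the fibre $Y$ preserves the residue eigenvalues, and so preserves the canonical extension.

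### 2.2. Results from complex Hodge theory

A *Viehweg–Zuo datum* on an integral variety $U$ consists of:

- log pairs $(Y,D)$ and $(Y,B)$ with $D\subset B$, and a projective birational morphism $Y\setminus D\to U$;
- a variation on $Y\setminus B$;
- a big line bundle $L$ on $Y$ and a nonzero map $\tau_0:L\to E^q$ whose iterates under $\theta$ extend to maps
$$\tau_j:L\otimes\operatorname{Sym}^jT_Y(-\log D)\to E^{q-j}.$$

**(C1)** In the situation of Theorem A(1), $U$ has a Viehweg–Zuo datum. Its variation is the cohomology of an auxiliary smooth projective family. See [VZ], [DLSZ, §2] and [De2].

**(C2)** Suppose a variation on $Y\setminus B$ has generically injective Kodaira–Spencer map. For sufficiently divisible $N$, the top Hodge piece of the canonical extension of $(\bigotimes_q\wedge^{\operatorname{rk}\operatorname{Fil}^q}V)^{\otimes N}$ is a big line bundle (Griffiths; see [Br, Proposition 2.4]). This gives a Viehweg–Zuo datum with $D=B$ and $E^{q'}=0$ for $q'>q$.

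**(C3)** For a polarizable VHS with unipotent local monodromy on a punctured compact curve, every line subsheaf of $\ker\theta$ has degree $\le0$ [Zuo].

**(C4)** Consider a polarizable rational VHS on $Y\setminus B$ with unipotent local monodromy. Let $B_1$ be a component of $B$, and $W$ the weight filtration of the residue on $V|_{B_1}$. Then $\operatorname{gr}_{\rm Fil}\operatorname{gr}^WV|_{B_1}$ is locally free. Each $\operatorname{gr}^W_iV|_{B_1}$ is the canonical extension of a polarizable rational VHS with unipotent local monodromy on the open stratum of $B_1$. See [CKS] and [FFS, §4].

These results are proved over $\mathbb C$, but their conclusions concern finitely many algebraic data. By spreading out and specializing, (C1) and (C2) hold over a finite extension of $K$.

### 2.3. Results from $p$-adic Hodge theory

Let $(Y,B,V)$ be defined over $F$, and take $k,\mathbb L$ as in (P). We use the period sheaves of [Sch]. They are functorial for maps of smooth rigid spaces over discretely valued fields with perfect residue field. Put $\mathcal O\mathbb C=\operatorname{gr}^0\mathcal O\mathbb B_{\rm dR}$ and $t=\log[\epsilon]$.

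For an invertible function $g$ with a system $g^\flat$ of $p$-power roots, put
$$\ell(g)=t^{-1}\log\bigl(g/[g^\flat]\bigr)\in\mathcal O\mathbb C .$$
The map $\ell$ turns products into sums. Changing the roots changes $\ell(g)$ by an element of $\mathbb Z_p$. The fibres of $\mathbb L\otimes\widehat{\mathcal O}$ carry the norm $|\cdot|$ for which any $\mathbb Z_p$-basis of $\mathbb L$ is orthonormal.

**(P1)** On $Y\setminus B$, the comparison isomorphism induces an isomorphism
$$\bigoplus_qE^q\otimes\mathcal O\mathbb C(-q)\cong\mathbb L\otimes\mathcal O\mathbb C$$
compatible with $\operatorname{gr}\nabla$. The kernel of $\operatorname{gr}\nabla$ on $\mathcal O\mathbb C$ is $\widehat{\mathcal O}$ [Sch, §§6–7]. Write $\iota:E^0\to\mathbb L\otimes\mathcal O\mathbb C$ for the resulting map.

**(P2)** The space $Y_k^{\rm an}$ has a finite cover by affinoids $Y_\alpha$ with the following properties. Each has a basis $(e_j)$ of $E^0$, and étale coordinates $T_1,\dots,T_d$ that are rational functions on $Y$, with $B\cap Y_\alpha=\{T_1\cdots T_d=0\}$. On the cover of $Y_\alpha\setminus B$ obtained by adjoining all roots of unity and all roots of the $T_i$,
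$$\iota(e_j)=P_j\bigl(\ell(T_1),\dots,\ell(T_d)\bigr),$$
where $P_j$ is a polynomial whose coefficients are **bounded** sections of $\mathbb L\otimes\widehat{\mathcal O}$.

Indeed, $\mathbb L$ extends to a Kummer étale local system on $Y$. By [DLLZ, Theorem 1.7], $D_{\rm dR,log}(\mathbb L)$ is the canonical extension $V$, with its filtration by subbundles. So $\iota$ extends over $B$ as a map to $\mathbb L\otimes\mathcal O\mathbb C_{\log}$. Rescaled algebraic coordinates give toric charts locally, and finitely many of these cover $Y_k^{\rm an}$. On the root cover of the whole of $Y_\alpha$ we have $\mathcal O\mathbb C_{\log}=\widehat{\mathcal O}[\ell(T_1),\dots,\ell(T_d)]$ [DLLZ, §2.3]. That cover is quasi-compact, which gives boundedness.

**(P3)** Suppose $\operatorname{Fil}^1V=0$ and $\operatorname{Fil}^{-\nu}V=V$. On $Y\setminus B$, put
$$\mathbb M=\mathbb L\otimes\mathbb B^+_{\rm dR},\qquad \mathbb M_0=(V\otimes\mathcal O\mathbb B_{\rm dR}^+)^{\nabla=0}.$$
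These are $\mathbb B^+_{\rm dR}$-local systems, with
$$t^\nu\mathbb M_0\subset\mathbb M\subset\mathbb M_0,\qquad \mathbb M_0/t=V\otimes\widehat{\mathcal O}.$$
The sheaf $\mathbb M/t$ is a successive extension of the $E^q\otimes\widehat{\mathcal O}(-q)$. See [Sch, Theorems 7.2 and 7.6, Proposition 7.9].

The natural map $\pi:\mathbb M/t\to\mathbb M_0/t$ satisfies
$$\pi(P_j(0))=e_j.\tag{2.1}$$
To see this, note that $\pi\otimes\mathcal O\mathbb C$ is the reduction modulo $t$ of the comparison map $\mathbb L\otimes\operatorname{Fil}^0\mathcal O\mathbb B_{\rm dR}\to V\otimes\operatorname{Fil}^0\mathcal O\mathbb B_{\rm dR}$. It therefore sends $\iota(e_j)$ to $e_j\otimes1$. Now take constant terms.

## 3. The key estimate and its consequences

We put a norm on a vector bundle over a projective variety by choosing bases on a finite affinoid cover. Different choices change the norm by a bounded factor, and bundle maps are bounded.

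Let $\eta_r$ be the Gauss point of radius $r$. Write $|g|_r$ and $\|\sigma\|_r$ for norms at $\eta_r$, so that $|\sum a_iz^i|_r=\max|a_i|r^i$. The symbol $\lesssim$ denotes an inequality up to a constant independent of $r$.

**Theorem 3.1.** *Let $(E,\theta)$ be the Higgs bundle of a variation on $Y\setminus B$. Let $f:\Delta^*\to Y^{\rm an}$ have image not contained in $B$, and let $\theta_f$ be the pulled-back Higgs field. Let $0\ne\sigma\in H^0(\Delta^*,f^*E^q)$. Assume one of the following:*

- **(a)** *$K$ is discretely valued of residue characteristic $p$, and $\theta_f\sigma=0$;*
- **(b)** *$K$ has residue characteristic $0$, and $\theta_f\sigma=0$;*
- **(c)** *$K$ has residue characteristic $p$, $f$ avoids $B$, and $E^{q'}=0$ for $q'>q$.*

*Then there is $m\in\mathbb Z$ such that $\|\sigma\|_r\gtrsim r^m$ for all small $r\in|K^\times|$.*

**Proof of Theorems A and B.** We may replace $K$ by a finite extension. Suppose first that $U$ is geometrically integral. Take a Viehweg–Zuo datum, from (C1) for Theorem A and from (C2) for Theorem B.

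Choose $N$ and sections $s_0,\dots,s_l$ of $L^N$ that embed a dense open $Y^\circ\subset Y\setminus B$ in $\mathbb P^l$. Shrink $Y^\circ$ so that $\tau_0$ vanishes nowhere on it and it maps isomorphically onto an open set $U\setminus\Sigma$.

Let $f$ have image not contained in $\Sigma$. Since $\Delta^*$ is a smooth curve, $f$ lifts to $Y\setminus D$. The line bundle $f^*L$ has a nowhere vanishing section $e$, because every divisor on $\Delta^*$ is principal: the product $\prod(1-a_i/z)$ converges whenever $a_i\to0$.

Since $f$ avoids $D$, the vector $v=df(z\partial_z)$ is a global section of $f^*T_Y(-\log D)$. Locally, $\Omega^1_Y(\log D)$ has a basis of forms $d\log T$ with $T$ a rational function. Every nonzero meromorphic function $g$ satisfies $|zg'/g|_r\le1$. Hence $\|v\|_r\lesssim1$. This is the logarithmic derivative lemma used in [CR].

Put $\sigma_j=\tau_j(e\otimes v^j)$. Then
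$$\sigma_0\neq0,\qquad \sigma_{j+1}=\theta(v)\sigma_j,\qquad \|\sigma_j\|_r\lesssim\|e\|_r .$$
For Theorem B in residue characteristic $p$, apply case (c) to $\sigma_0$. Otherwise apply case (a) or (b) to the last nonzero $\sigma_j$. In all cases we get $\|e\|_r\gtrsim r^m$.

Write $f^*s_i=g_ie^N$. The $s_i$ are bounded, so $|g_i|_r\lesssim r^{-mN}$. Thus each $g_i$ has at most a pole at $0$. It follows that $f$ comes from a point of $Y^\circ$ with values in $\operatorname{Frac}K\langle z\rangle$. By the valuative criterion, this point extends to $\operatorname{Spec}K\langle z\rangle\to\overline U$. So $f$ extends, which proves A(1).

Theorems A(2) and B follow by induction on $\dim U$. Indeed, $\Delta^*$ maps into an irreducible component, and quasi-finiteness of the moduli map or period map passes to $\Sigma$. ∎

**Proof of Corollary C.** Let $g:M^{\rm an}\to U^{\rm an}$ be analytic. If $M$ is a smooth curve, extend $g$ across the punctures and apply GAGA. For general $M$ we use the specialization argument of [JK] and [Sun].

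It suffices to show, for integral $M$, that the Zariski closure of the graph has dimension $\dim M$. The analytification of that closure is irreducible [Co], so it then equals the graph.

After a finite extension, choose a smooth rational point of $M$, étale coordinates $x$ centred there, and a regular function $\phi$ near its image. Let $G(x)$ be the Taylor series of $\phi\circ g$. Its coefficients lie in a countable field $k_0$. Choose a tuple $\lambda$ in $K$ algebraically independent over $k_0$.

By the case of curves, $G(\lambda s)$ is algebraic over $K(s)$, and hence over $k_0(\lambda,s)$. So $Q(\lambda,s,G(\lambda s))=0$ for a nonzero polynomial $Q$ over $k_0$. Take a nonzero homogeneous component of $Q$ for the weights $\deg\lambda_i=1$, $\deg s=-1$, and put $s=1$. This shows that $G$ is algebraic over $k_0(x)$, which gives the dimension bound.

Finally, an algebraic map from a connected group to $U$ can be transferred to $\mathbb C$. There it is constant, by [DLSZ] in case A, and in case B because a polarizable VHS on the complex line is constant. ∎

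In proving Theorem 3.1, we may assume by Remark 2.1 that $(Y,B,V)$ is defined over $F$. After a Tate twist, $q=0$. We may also enlarge $K$.

## 4. Proof of Theorem 3.1(a)

Enlarge $K$, keeping it discretely valued, so that it contains $k$ and has perfect residue field $\kappa$. Let $\varpi$ be a uniformizer.

Put $\Omega=\Delta^*\setminus f^{-1}(B)$. Since $\theta_f\sigma=0$, (P1) shows that $\iota\sigma$ is a section of $\mathbb L\otimes\widehat{\mathcal O}$ on $\Omega$. For a rank one point $x\in\Omega$, put
$$u(x)=|\iota\sigma(x)|.$$
By (P1), $u$ does not vanish identically on any nonempty open set. We bound $u$ at Gauss points and then apply a maximum principle.

**Lemma 4.1.** *Let $w=(z-a)/b$ with $a\in K$ and $b\in K^\times$. Suppose the circle $|w|=1$ lies in $\Delta^*$, and let $x$ be its Gauss point. Then $u(x)\le c_K\|\sigma(x)\|$, with $c_K$ independent of $a$ and $b$.*

*Proof.* Choose $Y_\alpha$ containing $f(x)$, and write $\sigma=\sum\sigma_je_j$. Each $T_i\circ f$ is a nonzero meromorphic function on the circle. It therefore has the form $\varpi^ng_1/g_2$, with $n\in\mathbb Z$ and with $g_1,g_2\in\mathcal O_K\langle w^{\pm1}\rangle$ of Gauss norm $1$.

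Take an affinoid containing $x$ that maps to $Y_\alpha\setminus B$ and on which all these $g_1,g_2$ have absolute value $1$. Pass to an affinoid perfectoid pro-étale cover, over the completion of $\overline K$, that carries all the required roots. There $\mathcal O\mathbb C=\widehat{\mathcal O}[\ell(w)]$.

Let $\ell_0(g)$ denote the constant term of $\ell(g)$. The section $\iota\sigma$ equals its own constant term, so
$$\iota\sigma=\sum_j\sigma_j\,P_j\bigl(\ell_0(T_1\circ f),\dots,\ell_0(T_d\circ f)\bigr).$$
By (P2), it suffices to bound $\ell_0(T_i\circ f)$ in terms of $K$ alone. Now $\ell(\varpi)$ is a constant and $|n|\le1$. So it suffices to bound $\ell_0(g)$ for $g=g_1,g_2$.

Taylor's formula gives
$$g(w)\equiv g([w^\flat])+wg'(w)\,t\,\ell(w)\pmod{\operatorname{Fil}^2}.$$
Therefore
$$\ell_0(g)=t^{-1}\bigl(g([w^\flat])/[g^\flat]-1\bigr).$$

Let $\xi$ generate the kernel of $\mathbb A_{\inf}\to\widehat{\mathcal O}^+$. The ring $\mathcal O_K$ is a finite $W(\kappa)$-module. So its image in $B_{\rm dR}^+/\xi^2$ lies in $p^{-N}A_{\inf}/\xi^2$, for some $N$ depending only on $K$. Hence $g([w^\flat])\in p^{-N}\mathbb A_{\inf}/\xi^2$.

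Since $|g|=1$, the element $[g^\flat]$ is a unit of $\mathbb A_{\inf}$. Thus $g([w^\flat])/[g^\flat]-1$ lies in $p^{-N}\mathbb A_{\inf}/\xi^2$. It maps to $0$ in $\widehat{\mathcal O}$, so it lies in $p^{-N}\xi\mathbb A_{\inf}/\xi^2$. We conclude that $|\ell_0(g)|\le|p|^{-N}|\xi/t|$, where $\xi/t$ is taken modulo $t$ and is a fixed constant. ∎

**Lemma 4.2.** *Let $A\subset\Omega$ be a closed annulus minus finitely many open discs. For $h\in\mathcal O(A)$ and $n\ge1$, the function $|h|u^n$ attains its maximum on the Shilov boundary of $A$.*

*Proof.* Adjoin $\overline K$ and $z^{1/p^\infty}$, and then trivialize $\mathbb L$. This gives an affinoid perfectoid tower $(A_j)$ of finite étale covers of $A$. By [Sch, Lemmas 4.6 and 4.10], the coordinates of $\iota\sigma$ are uniform limits of functions $g\in\mathcal O(A_j)$. Each $|hg^n|$ attains its maximum on the Shilov boundary of $A_j$, which lies over that of $A$. Pass to the limit. ∎

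Fix $x_0\in\Omega$ with $u(x_0)>0$ and $r_0=|z(x_0)|<1$. We claim that for all $m\in\mathbb Z$ and all $r<r_0$ in $|K^\times|$,
$$r_0^{-m}u(x_0)\le\max\{u(\eta_1),\ r^{-m}u(\eta_r)\}.\tag{4.1}$$

The annulus $r\le|z|\le1$ contains finitely many points $a_i$ of $f^{-1}(B)$. They are defined over a finite extension $K'$. Put $h=\prod(z-a_i)$. Remove from the annulus the open discs of small radius $\delta\in|K'^\times|$ around the $a_i$, and apply Lemma 4.2 to $|hz^{-mn}|u^n$.

The Shilov boundary consists of $\eta_1$, $\eta_r$, and the Gauss points of the circles $|z-a_i|=\delta$. By Lemma 4.1 over $K'$, the function $u$ stays bounded at the latter points as $\delta\to0$. Since $|h|$ tends to $0$ there, these points contribute nothing in the limit. Now take $n$-th roots and let $n\to\infty$. The factor $|h|^{1/n}$ tends to $1$ at $x_0$, $\eta_1$ and $\eta_r$. This proves (4.1), in which $c_{K'}$ no longer appears.

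Choose $m$ with $r_0^{-m}u(x_0)>u(\eta_1)$. Then (4.1) gives $u(\eta_r)\gtrsim r^m$. Lemma 4.1 over $K$ gives $\|\sigma\|_r\gtrsim r^m$. ∎

## 5. Proof of Theorem 3.1(b)

Here the maximum principle comes from the special fibres of formal models of annuli. We need a version of (C3) for curves inside the boundary. The induction below follows Kawamata [Ka].

**Lemma 5.1.** *Let $(E,\theta)$ come from a polarizable rational VHS with unipotent local monodromy on a complex log pair $(Y,B)$. Let $g:C\to Y$ be a morphism from a smooth connected projective curve. Let $v$ be a rational section of $g^*T_Y(-\log B)$ whose image in $g^*T_Y$ is $dg(\partial)$, for a nonzero rational vector field $\partial$ on $C$. Then every line subsheaf $N\subset g^*E$ killed by $\theta(v)$ has degree $\le0$.*

*Proof.* If $g(C)\not\subset B$, this is (C3), since unipotent canonical extensions commute with pullback.

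Otherwise $g(C)$ lies in a component $B_1$. By (C4), $W$ induces a filtration of $E|_{B_1}$ by subbundles. Take $i$ minimal with $N\subset g^*W_iE$. Then $N$ injects into $g^*\operatorname{gr}^W_iE$. The residue along $B_1$ acts as zero on $\operatorname{gr}^W_i$. So $\theta(v)$ acts there through the Higgs field of the VHS on $B_1$, evaluated on the image of $v$ in the logarithmic tangent bundle of $B_1$. Conclude by induction on $\dim Y$. ∎

Enlarge $K$ so that it is algebraically closed. The number field $F$ lies in $\mathcal O_K$, so varieties and bundles over $F$ have constant models over $\mathcal O_K$.

By Kawamata's covering lemma [Ka], there is a finite flat cover of log pairs $\rho:(Y',B')\to(Y,B)$ on which the local monodromy becomes unipotent. Let $E'$ be the Higgs bundle of the canonical extension on $Y'$. The residues of $\rho^*V$ have non-negative integer eigenvalues. So there is a map of Higgs bundles $\rho^*E\to E'$ that is an isomorphism off $B'$.

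Let $S$ be the normalization of $\Delta^*\times_YY'$. It is finite and flat over $\Delta^*$. Let $f':S\to Y'$ be the projection, and $\sigma'$ the image of $\sigma$ in $f'^*E'$. Put $u=\|\sigma'\|$, using the norm given by the model $E'_{\mathcal O_K}$. Then $u\lesssim\|\sigma\|$.

Let $S_r$ be the preimage of the annulus $r\le|z|\le1$. The section $\sigma'$ spans a line subbundle, which defines a map from $S_r$ to the projective bundle of lines in $E'$. By semistable reduction [BL], this map extends to a strictly semistable formal model $\mathfrak S$ of $S_r$. We obtain a line subbundle $\mathfrak N$ of the pullback of $E'$ to $\mathfrak S$. The function $u$ is the norm of $\sigma'$ for the model $\mathfrak N$.

Let $C$ be a complete component of the special fibre. Let $\partial$ generate the relative tangent sheaf of $\mathfrak S$ near the generic point of $C$. Near that point, every nonzero function $g$ is a constant times a unit, so $\partial g/g$ is integral. Thus $df'(\partial)$ is an integral section of the logarithmic tangent bundle.

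Its reduction $v$ satisfies the hypothesis of Lemma 5.1. Reducing the equation $\theta_{f'}\sigma'=0$ shows that $\theta(v)$ kills $\mathfrak N|_C$. The residue field has characteristic $0$, so Lemma 5.1 and the Lefschetz principle give $\deg\mathfrak N|_C\le0$.

By the Poincaré–Lelong formula [Th], the Laplacian of $\log u$ away from the Shilov boundary is
$$\delta_{\operatorname{div}\sigma'}-\sum_{C\text{ complete}}\deg(\mathfrak N|_C)\,\delta_{x_C}\ \ge 0,$$
where $x_C$ is the point corresponding to $C$. Hence $\log(|z|^{-m}u)$ is subharmonic for every $m$. It therefore attains its maximum on $S_r$ at a point over $\eta_1$ or $\eta_r$.

Fix $x_0\in S$ with $u(x_0)>0$ and $|z(x_0)|<1$. Choose $m$ so that $|z(x_0)|^{-m}u(x_0)$ exceeds all values of $u$ over $\eta_1$. For $r<|z(x_0)|$, the maximum is then attained over $\eta_r$. This gives $\|\sigma\|_r\gtrsim r^m$. ∎

## 6. Proof of Theorem 3.1(c)

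Enlarge $K$ so that it is algebraically closed. Lemma 4.1 is no longer available, because it used the canonical bounded map from $\mathcal O_K$ to $B_{\rm dR}^+/\xi^2$. Instead we use the two lattices in (P3) to construct a connection with a regular singularity at $0$.

In this section, a connection is a $K$-linear operator satisfying the Leibniz rule for $z\partial_z$. Put $R=K\langle z\rangle$.

**Lemma 6.1.**

1. *Let $H$ be a finite free $R$-module with a connection $\nabla$ that is nilpotent on $H/zH$. Over a smaller disc, $H$ has a basis in which $\nabla$ has a constant nilpotent matrix.*
2. *Let $Q$ be a finite module with connection over a closed annulus $A$. Let $S\subset Q$ be a finite-dimensional $\nabla$-stable $K$-subspace on which $\nabla$ is nilpotent. Then $S\otimes_K\mathcal O(A)\to Q$ is split injective as a map of modules.*

*Proof.* (1) This is the classical Fuchs argument. Let $\sum N_iz^i$ be the matrix of $\nabla$, of size $n$. A base change $1+\sum_{j\ge1}X_jz^j$ transforms it into $N_0$ if, with $X_0=1$,
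$$(j+\operatorname{ad}N_0)X_j=-\sum_{i=1}^jN_iX_{j-i}.$$
Since $\operatorname{ad}N_0$ is nilpotent, $(j+\operatorname{ad}N_0)^{-1}$ has norm $O(|j|^{-2n})$. Hence $|X_j|\le c^j|j!|^{-2n}$ for some $c$. This grows at most exponentially, so the base change converges and is invertible on a smaller disc.

(2) Choose a complete flag $(S_i)$ with $\nabla S_i\subset S_{i-1}$. Suppose the kernel $J$ is nonzero, and take $i$ minimal with $J\cap(S_i\otimes\mathcal O(A))\neq0$. This intersection embeds in $(S_i/S_{i-1})\otimes\mathcal O(A)$ as a nonzero ideal stable under $z\partial_z$. Such an ideal is the unit ideal.

The element $x$ corresponding to $1$ is horizontal. Write $x=\sum x_jz^j$ with $x_j\in S$. Then $(j+\nabla)x_j=0$, so $x=x_0$. This is impossible, because $S\cap J=0$. So the map is injective. Its cokernel carries a connection and is therefore projective. ∎

We may shrink the disc and substitute $z\mapsto z^e$, since neither affects the estimate. We write $\mathbb L,\mathbb M,\mathbb M_0$ also for their pullbacks under $f$, and put $n=\operatorname{rk}\mathbb L$.

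**Step 1: extending the local system.** Every finite étale cover of $\Delta^*$ is a disjoint union of Kummer covers over a smaller punctured disc ([Lü]; see also [DLLZ2, §4.2]). We may therefore assume that $\mathbb L/p^4$ is trivial.

The monodromy group is then pro-$p$. So each $\mathbb L/p^j$ extends uniquely across $0$ after adjoining some $z^{1/p^i}$. Hence $\mathbb L$ extends to a local system on the perfectoid disc
$$\widetilde\Delta=\operatorname{Spa}K\langle z^{1/p^\infty}\rangle.$$
The extension is equivariant for the automorphism $\gamma:z^{1/p^i}\mapsto\zeta_{p^i}z^{1/p^i}$, where $\epsilon=(\zeta_{p^i})_i$. In particular, $\mathbb M$ is defined on all of $\widetilde\Delta$.

Below, $A$ is either $\Delta$ or an annulus $r\le|z|\le1$, and $\widetilde A$ is its preimage in $\widetilde\Delta$. We use $\mathbb M_0$ only on annuli. On $\widetilde A$, finite locally free modules over $\widehat{\mathcal O}$ or $\mathbb B^+_{\rm dR}$ are acyclic and correspond to finite projective modules [SW, §17.1].

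**Step 2: a good basis of $\mathbb M/t$.** We use the Tate–Sen method, as in [Fa]. There is an orthogonal decomposition
$$\widehat{\mathcal O}(\widetilde A)=\mathcal O(A)\oplus\mathcal O(A)^\perp,$$
where the second summand is the closed span of the non-integral powers of $z$. On that summand, $\gamma-1$ has an inverse of norm at most $|p|^{-1}$.

The group $H^1(\widetilde\Delta,\mathbb L\otimes\widehat{\mathcal O}^+)$ is almost zero, by [Sch, Lemma 4.12] and dévissage. So $p$ times the constant basis of $\mathbb L/p^4$ lifts to global sections. Dividing by $p$ gives a basis $b=(b_1,\dots,b_n)$ of $\mathbb L\otimes\widehat{\mathcal O}^+$ with $\gamma b=bG$ and $|G-1|\le|p|^3$.

Write $G=1+G_0+G_1$ according to the decomposition, and solve $(1-\gamma)X=G_1$ in the second summand. The basis $b(1+X)$ has matrix $(1+X)^{-1}G(1+\gamma X)$. This differs from $1+G_0$ by at most $|p|^3|X|\le|p|^2|G_1|$. Iterating, we may assume $G\in\operatorname{GL}_n(R)$, still with $|G-1|\le|p|^3$. The basis $b$ remains orthonormal at every point.

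Put $H=\bigoplus Rb_i$. By perturbation, $\gamma-1$ is bijective on $H\otimes_R\mathcal O(A)^\perp$.

Call a $\gamma$-module $N$ *Fitting* if $N=N^u\oplus N'$, with $\gamma-1$ nilpotent on $N^u$ and bijective on $N'$. Equivalently, $N\to N[(\gamma-1)^{-1}]$ is surjective with kernel killed by a power of $\gamma-1$. By the snake lemma, extensions of Fitting modules are Fitting, and $N\mapsto N^u$ is exact on them.

Let $A$ be an annulus. By (P3), $(\mathbb M/t)(\widetilde A)$ is a successive extension of the modules $H^0(A,f^*E^q)\otimes\widehat{\mathcal O}(\widetilde A)$. So it is Fitting, and its unipotent part has rank $n$ over $\mathcal O(A)$. That part lies in $H\otimes\mathcal O(A)$, so $G$ is unipotent.

It follows that for every $A$, including $A=\Delta$, the module $(\mathbb M/t)(\widetilde A)$ is Fitting with unipotent part $H\otimes\mathcal O(A)$.

**Step 3: a connection.** Let $N$ be one of $\mathbb B^+_{\rm dR}(\widetilde A)$, $\mathbb M(\widetilde A)$, $\mathbb M_0(\widetilde A)$. Then $N/t$ is Fitting, and hence so is each $N/t^j$. Thus $N^u=\varprojlim_j(N/t^j)^u$ is a direct summand of $N$, and $N^u/t=(N/t)^u$. Denote these three summands by $\mathcal R(A)$, $\mathcal M(A)$, $\mathcal M_0(A)$. Their reductions modulo $t$ are respectively
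$$\mathcal O(A),\qquad H\otimes\mathcal O(A),\qquad H^0(A,f^*V).$$

The ring $\mathcal R(A)$ is $t$-adically complete with noetherian reduction, so it is noetherian. The module $\mathcal M(A)$ is free of rank $n$ over it. On annuli,
$$t^\nu\mathcal M_0(A)\subset\mathcal M(A)\subset\mathcal M_0(A).$$
The element $Z=[z^\flat]$ satisfies $\gamma Z=e^tZ$, so it lies in $\mathcal R(A)$. It is a unit when $A$ is an annulus.

The series $\log\gamma$ converges $t$-adically on these modules and satisfies the Leibniz rule. As in [LZ], we put
$$\nabla=t^{-1}\log\gamma .$$
Since $\gamma$ acts trivially on $\mathcal R(A)/t$ and on $\mathcal M_0(A)/t$, the operator $\nabla$ preserves $\mathcal R(A)$ and $\mathcal M_0(A)$. It need not preserve $\mathcal M(A)$.

We have $\nabla Z=Z$. So $\nabla$ induces a $K$-derivation of $\mathcal O(A)$ sending $z$ to $z$. Derivations of affinoid algebras are continuous, so this one is $z\partial_z$. Thus $\nabla$ induces a connection on $f^*V$.

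Write $\mathcal R=\mathcal R(\Delta)$ and $\mathcal M=\mathcal M(\Delta)$. Evaluation at the origin gives an equivariant map
$$\mathcal M/Z\mathcal M\to\mathbb L_0\otimes_{\mathbb Z_p}B^+_{\rm dR},$$
where $\mathbb L_0$ is the stalk. This is an isomorphism modulo $t$. Both sides are $t$-adically complete and the target is $t$-torsion-free, so it is an isomorphism.

On the target, $\gamma$ acts through an automorphism of $\mathbb L_0$. That automorphism is conjugate over $K$ to $G(0)$, so it is unipotent. Consequently
$$\nabla^n\bigl(\mathcal M[1/t]\bigr)\subset Z\,\mathcal M[1/t].\tag{6.1}$$

**Step 4: a stable lattice across the origin.** Define
$$\mathcal M_1=\{x\in\mathcal M[1/t]:\ x|_A\in\mathcal M_0(A)\text{ for all annuli }A\}.$$
This is a $\nabla$-stable $\mathcal R$-module containing $\mathcal M$.

It is contained in $t^{-\nu}\mathcal M$. Indeed, suppose $t^{-j}y\in\mathcal M_1$ with $y\in\mathcal M$ and $j>\nu$. Then $y|_A\in t\mathcal M(A)$. Since $H\to H\otimes\mathcal O(A)$ is injective, $y\in t\mathcal M$, and we can lower $j$. In particular, $\mathcal M_1$ is finitely generated.

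Since $Z$ is a unit on annuli, (6.1) gives $\nabla^n\mathcal M_1\subset Z\mathcal M_1$.

By the definition of $\mathcal M_1$, the finite $R$-module $H_1=\mathcal M_1/t\mathcal M_1$ injects horizontally into $H^0(\Delta^*,f^*V)$. So $H_1$ is torsion-free, and hence free. Its connection is nilpotent modulo $z$. The restriction of $\pi$ to $H=\mathcal M/t$ factors as
$$H\to H_1\hookrightarrow H^0(\Delta^*,f^*V).$$

By Lemma 6.1(1), on a smaller closed disc $\Delta'$ the module $H_1$ has a basis on whose $K$-span $\nabla$ acts nilpotently. Let $w_1,\dots,w_s$ be a basis of the image of that span in $H^0(\Delta'\setminus\{0\},f^*V)$. By Lemma 6.1(2), the $w_j$ form a basis of a subbundle of $f^*V$. The factorization above gives
$$\pi(b_i)=\sum_jh_{ij}w_j,\qquad h_{ij}\in\mathcal O(\Delta').\tag{6.2}$$
The functions $h_{ij}$ are analytic on the whole disc $\Delta'$, so they are bounded.

**Step 5: the estimate.** Let $\bar x$ be a geometric point of $\widetilde\Delta$ over $\eta_r\in\Delta'$. By (2.1) and (P2), $\sigma(\bar x)$ has a preimage under $\pi$ of norm $\lesssim\|\sigma\|_r$. Write this preimage as $\sum c_ib_i(\bar x)$. Since $b$ is orthonormal, $|c_i|\lesssim\|\sigma\|_r$.

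By (6.2), $\sigma(\bar x)$ lies in the span of the $w_j(\bar x)$. A section of a vector bundle that vanishes at a Gauss point is zero. Applying this to the quotient of $f^*V$ by the span of the $w_j$, we get $\sigma=\sum g_jw_j$, with each $g_j$ analytic on $\Delta'\setminus\{0\}$.

Comparing coefficients gives $g_j(\bar x)=\sum_ic_ih_{ij}(\bar x)$. Hence $|g_j|_r\lesssim\|\sigma\|_r$. Since $\sigma\ne0$, some $g_j$ has a nonzero Laurent coefficient $a_m$. Therefore
$$\|\sigma\|_r\gtrsim|g_j|_r\ge|a_m|r^m .$$
This proves Theorem 3.1(c), and completes the proofs of Theorems A and B. ∎
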